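\documentclass{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage{mathptmx}
\usepackage{microtype}
\usepackage{colonequals}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\numberwithin{equation}{subsection}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
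\newcommand{\Val}{\operatorname{Val}}

\begin{document}

\title[Log canonical thresholds and valuations]{Semicontinuity of log canonical thresholds and \\ approximation by divisorial valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The log canonical threshold of an ideal is shown to be lower semicontinuous in smooth families over any Noetherian base, and so in positive and in mixed characteristic. In place of resolution of singularities we prove that, over an algebraically closed valued field of any residue characteristic, the log discrepancy of a real valuation is determined by the log discrepancies of the divisorial valuations near it.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth variety over an algebraically closed field. The log canonical threshold of an ideal $\fa$ at a closed point $x$ of $X$ is
\[
\lct_x(\fa)\colonequals\inf_E \frac{A_X(E)}{\ord_E(\fa)}\,,
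\]
where $E$ runs over the prime divisors over $X$ whose center contains $x$, and $A_X(E)$ is the log discrepancy of $E$. The threshold is $0$ for the zero ideal, and $\infty$ when $x\notin V(\fa)$. Over the complex numbers it is lower semicontinuous in families, by work of Varchenko~\cite{Varchenko} and of Demailly and Koll\'ar~\cite{DK}. Musta\c{t}\u{a}~\cite{Mustata} gave a proof with jet schemes, in which a log resolution ensures that only finitely many thresholds occur in the family. Zhu~\cite{Zhu} extended the description of the threshold by jet schemes to all characteristics. This shows that the threshold can only drop under specialization. However, it presents the locus where the threshold is at least $c$ only as an intersection of countably many open sets, and over $\overline{\mathbb F}_p$ such an intersection can contain the generic point and no closed point. The same methods give semicontinuity of minimal log discrepancies for exponents below the threshold; see Shibata~\cite{Shibata}. Our main result, proved in Section~\ref{sec:families}, is the semicontinuity theorem with no hypothesis on the characteristic or the dimension.

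\begin{theorem}
\label{thm:lsc}
Let $X\to S$ be a smooth morphism of Noetherian schemes and $\fa$ a coherent ideal on $X$. For each real number $c$ the set
\[
\{\xi\in X\mid \lct_\xi(X/S,\fa)>c\}
\]
is open. When $X\to S$ is also proper, the log canonical threshold of $\fa$ on the geometric fiber over $s$ is a lower semicontinuous function of $s\in S$.
\end{theorem}

Here $\lct_\xi(X/S,\fa)$ is the threshold of the ideal generated by $\fa$ on $X\times_S\Spec\overline{\kappa(\xi)}$, taken at the closed point defined by $\xi$. Resolution of singularities in large characteristic is the subject of a recent report by Perry and Schreieder~\cite{PS}. No form of resolution, local uniformization or alteration is used below.

The proof produces a real valuation as a limit of divisors on special fibers. The difficulty is to get back from this valuation to a divisor. The following theorem, proved in Section~\ref{sec:approx}, does that. In it $\Val K$ is the space of real valuations on $K$ that extend the one on $k$. The number $A(v,\omega)$ is the log discrepancy of $v$ with respect to $\omega$, that is, minus the logarithm of Temkin's K\"ahler seminorm~\cite{Temkin} of $\omega$; see \ref{ss:valuations} and \ref{ss:discrepancy}.

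\begin{theorem}
\label{thm:approx}
Let $k$ be an algebraically closed field with a real valuation, possibly trivial, let $K$ be a finitely generated extension of transcendence degree $n\ge1$, and let $\omega\in\Omega^n_{K/k}$ be nonzero. Fix $v\in\Val K$, a finite set $F\subseteq K^\times$, and real numbers $c>A(v,\omega)$ and $\eps>0$.
\begin{enumerate}[\quad\rm(1)]
\item
There is an Abhyankar valuation $w\in\Val K$ with $A(w,\omega)<c$ and $w=v$ on $F$.
\item
There is a divisorial valuation $w\in\Val K$ with $A(w,\omega)<c$ such that, for each $f\in F$, the numbers $w(f)$ and $v(f)$ have the same sign and differ by less than $\eps$.
\end{enumerate}
Thus $A(-,\omega)$ is the largest lower semicontinuous function on $\Val K$ that extends its restriction to the divisorial valuations.
\end{theorem}

In residue characteristic zero, Temkin~\cite{Temkin} and Mauri, Mazzon and Stevenson~\cite{MMS} compare the K\"ahler seminorm with functions defined by extension from divisors, such as the log discrepancy of Jonsson and Musta\c{t}\u{a}~\cite{JM}. In characteristic $p$, Canton~\cite{Canton} defines a log discrepancy by means of the Frobenius map, and proves the corresponding comparison assuming that log resolutions exist. The closest unconditional result known to us is due to H\"ubner and Temkin~\cite{HT}. They find divisorial points in the wild locus of a cover by moving along the fibers of a curve fibration. We move a valuation in the same way; what has to be added is control of its log discrepancy.

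As applications, Musta\c{t}\u{a}'s formula for the threshold converges uniformly over all ideals and all fields, and limits of thresholds in characteristic $p$ are again thresholds; see Corollaries~\ref{cor:uniform} and \ref{cor:limits}.

\section{Valuations and log discrepancies}
\label{sec:approx}
In this section $k$, $K$ and $n$ are as in Theorem~\ref{thm:approx}. Valuations are real valued and written additively. The sign of a real number is $1$, $0$ or $-1$.

\subsection{Valuations}
\label{ss:valuations}
The set $\Val K$ carries the topology of pointwise convergence on $K^\times$. For $v\in\Val K$, let $r(v)$ be the transcendence degree of the residue field of $v$ over that of $k$, plus the rational rank of $v(K^\times)/v(k^\times)$. This number does not change in algebraic extensions, and it is at most $n$. One calls $v$ \emph{Abhyankar} if $r(v)=n$.

An Abhyankar valuation is \emph{divisorial} if $v(K^\times)=v(k^\times)$, or if $k$ is trivially valued and $v(K^\times)$ is cyclic. Over a trivially valued field, a nontrivial divisorial valuation with a center on a model $X$ of $K$ is a positive multiple of $\ord_E$ for a prime divisor $E$ over $X$; see \cite[Lemma~2.45]{KM}.

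A valuation is \emph{monomial} in $g_1,\dots,g_i$ if the value of each polynomial in these elements, with coefficients in $k$, is the least of the values of its terms. Its restriction to $k(g_1,\dots,g_i)$ then has $r=i$.

\subsection{Log discrepancies}
\label{ss:discrepancy}
By \emph{coordinates} on $K$ we mean a tuple $g=(g_1,\dots,g_n)$ in $K^\times$ for which the form
\[
\dlog g\colonequals\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_n}{g_n}
\]
is nonzero. Equivalently, $K$ is a finite separable extension of $k(g)$. For $v\in\Val K$ and a nonzero $\omega\in\Omega^n_{K/k}$ set
\[
A(v,\omega)\colonequals\sup_g\, v\Bigl(\frac{\omega}{\dlog g}\Bigr)\in\bbR\cup\{\infty\}\,,
\]
where $g$ runs over all coordinates. Being a supremum of continuous functions, $A(-,\omega)$ is lower semicontinuous.

The K\"ahler seminorm of $\omega$ is the infimum of $\max_i e^{-v(a_i)}$ over all expressions $\omega=\sum_i a_i\dlog g^{(i)}$. Since $\Omega^n_{K/k}$ has dimension one, expressions with one term suffice, so the seminorm equals $e^{-A(v,\omega)}$. Only the definition above is used in the proofs.

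Set $\sigma(v,g)\colonequals A(v,\dlog g)$. This number is nonnegative, and
\begin{equation}
\label{eq:slack}
A(v,\omega)=v\Bigl(\frac{\omega}{\dlog g}\Bigr)+\sigma(v,g)\,.
\end{equation}
In particular, when $A(v,\omega)$ is finite there are coordinates with $\sigma(v,g)$ arbitrarily small.

\begin{remark}
\label{rem:divisor}
Suppose $k$ is trivially valued, and let $E$ be a prime divisor on a normal model of $K$. Choose a local equation $y_1$ of $E$, and units $y_2,\dots,y_n$ along $E$ whose residues form a separating transcendence basis of $k(E)$. For $f\in K^\times$ the form $df/f$ is the sum of an integer multiple of $dy_1/y_1$ and a form regular along $E$. Hence $\dlog g/\dlog y$ is regular along $E$ for all coordinates $g$. Therefore $\sigma(\ord_E,y)=0$ and
\[
A(\ord_E,\omega)=\ord_E(\omega)+1\,.
\]
When $\omega$ generates the canonical sheaf of a smooth model $X$ at the center of $E$, this is $A_X(E)$. Note also that $A(tv,\omega)=tA(v,\omega)$ for $t>0$.
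\end{remark}

\subsection{Taylor expansions}
\label{ss:taylor}
Fix coordinates $g$ and variables $s=(s_1,\dots,s_n)$. As $K$ is finite and separable over $k(g)$, there is a unique homomorphism of $k$-algebras
\[
T\colon K\longrightarrow K[[s]]\,,\qquad Tf=\sum_\alpha T_\alpha(f)s^\alpha\,,
\]
with $T_0(f)=f$ and $Tg_i=g_i(1+s_i)$. The coefficient of $s_i$ is the derivation $D_i\colonequals g_i\,\partial/\partial g_i$. More generally, $T_\alpha=g^\alpha\partial^{[\alpha]}$, where the $\partial^{[\alpha]}$ are the Hasse derivatives with respect to $g$.

For $v\in\Val K$ and $\delta\ge0$ set
\[
v_\delta\Bigl(\sum_\alpha a_\alpha s^\alpha\Bigr)\colonequals\inf_\alpha\,\{v(a_\alpha)+\delta|\alpha|\}\,.
\]
The series with $v_\delta>-\infty$ form a ring, on which $v_\delta(GH)\ge v_\delta(G)+v_\delta(H)$. For $\delta'>\delta$ the infimum defining $v_{\delta'}$ is attained on this ring, so $v_{\delta'}$ is a valuation on it, by Gauss's lemma. Set
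\[
\tau(v,g)\colonequals\inf\{\delta\ge0\mid v_\delta(Tf)=v(f)\text{ for all }f\in K^\times\}\,.
\]
Thus $\tau(v,g)\le\delta$ means that $v(T_\alpha f)\ge v(f)-\delta|\alpha|$ for all $f$ and $\alpha$. For a given $\delta$ the elements $f$ with $v_\delta(Tf)=v(f)$ form a subgroup of $K^\times$, because the condition says that $Tf/f=1+G$ with $G\in(s)$ and $v_\delta(G)\ge0$. These definitions apply also to valuations on the subfield $k(g)$.

The invariant $\sigma$ involves only first derivatives, and $\tau$ involves all of them. They are nevertheless comparable, with constants independent of the degree of $K$ over $k(g)$.

\begin{lemma}
\label{lem:compare}
For any $v\in\Val K$ and coordinates $g$ one has
\[
\sigma(v,g)\le n\,\tau(v,g)\qquad\text{and}\qquad \tau(v,g)\le2\,\sigma(v,g)\,.
\]
\end{lemma}

\begin{proof}
For any coordinates $h$ one has $\dlog h/\dlog g=\det(D_ih_j/h_j)$. Each entry of this matrix has value at least $-\tau(v,g)$, which gives the first inequality.

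For the second one, assume that $\sigma\colonequals\sigma(v,g)$ is finite. If $h$ is obtained from $g$ by replacing $g_i$ with $f\in K^\times$, then $\dlog h/\dlog g=D_if/f$. Hence
\begin{equation}
\label{eq:first}
v(D_if)\ge v(f)-\sigma\qquad\text{for all $f\in K$ and all $i$.}
\end{equation}
We deduce $\tau(v,g)\le2\sigma$ from \eqref{eq:first} alone.

Suppose first that the valuation on $k$ is nontrivial, so that $v(k^\times)$ is dense in $\bbR$. Write $k^\circ\subseteq K^\circ$ for the valuation rings and fix $\delta>\sigma$. Multiplying the $g_i$ by constants does not change $T$. We may thus assume that each $g_i$ is in $K^\circ$, and that there is $\pi\in k^\circ$ with
\[
\sigma+v(g_i)\le v(\pi)\le\delta\qquad\text{for all $i$.}
\]
Gabber and Ramero~\cite[Theorem~6.5.20]{GR} prove that the $K^\circ$-module $\Omega_{K^\circ/k^\circ}$ is torsion-free for any valued extension $K$ of an algebraically closed valued field $k$. For $f\in K^\circ$ the identity
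\[
\pi\,df=\sum_i\frac{\pi D_if}{g_i}\,dg_i
\]
holds in $\Omega_{K/k}$, and its coefficients are in $K^\circ$ by \eqref{eq:first}. So it holds in $\Omega_{K^\circ/k^\circ}$. Consequently $\pi$ annihilates each $k^\circ$-linear derivation from $K^\circ$ to a $K^\circ$-module that vanishes on $g_1,\dots,g_n$.

For $q=2,4,8,\dots$ set $\delta_q\colonequals(2-2/q)\delta$. We claim that
\[
v(T_\alpha f)\ge-\delta_q|\alpha|\qquad\text{for $f\in K^\circ$ and $|\alpha|<q$.}
\]
When $q=2$ this follows from \eqref{eq:first}. Assume it holds for $q$. In the ring $K[s]/(s)^{2q}$, whose elements we represent by polynomials of degree less than $2q$, let $B$ be the subring defined by $v_{\delta_q}\ge0$ and let $I$ be the ideal $(s)^q$. Since $I^2=0$, the group $M\colonequals I/(I\cap B)$ is a module over $B/(I\cap B)$. By hypothesis, $T$ induces a homomorphism of $k^\circ$-algebras $K^\circ\to B/(I\cap B)$, and this makes $M$ a $K^\circ$-module.

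For $f\in K^\circ$ let $T'f$ be the part of $Tf$ of degree less than $q$, and $T''f$ the part in degrees $q$ to $2q-1$. Given $f,h\in K^\circ$, the part of $T'f\cdot T'h$ of degree at least $q$ lies in $I\cap B$. Therefore
\[
T''(fh)\equiv T'f\cdot T''h+T'h\cdot T''f\pmod{I\cap B}\,.
\]
In other words, $T''$ induces a $k^\circ$-linear derivation $K^\circ\to M$. It vanishes on the $g_i$ because $q\ge2$, so $\pi T''f$ is in $B$. For $q\le|\alpha|<2q$ this gives
\[
v(T_\alpha f)\ge-\delta_q|\alpha|-\delta\ge-(\delta_q+\delta/q)|\alpha|=-\delta_{2q}|\alpha|\,,
\]
and the claim follows.

Thus $v(T_\alpha f)\ge-2\delta|\alpha|$ for all $f\in K^\circ$ and all $\alpha$. Each $f\in K^\times$ has constant multiples with arbitrarily small nonnegative value, so $v(T_\alpha f)\ge v(f)-2\delta|\alpha|$. As $\delta>\sigma$ was arbitrary, $\tau(v,g)\le2\sigma$.

Suppose now that $k$ is trivially valued. Let $k'$ be the field $k((t^{\bbQ}))$ of Hahn series, with the $t$-adic valuation; it is algebraically closed. The ring $K\otimes_kk'$ embeds in $K((t^{\bbQ}))$. The coefficients of an element $\sum a_\gamma t^\gamma$ of this ring span a finite dimensional $k$-vector space, so $v$ takes finitely many values on them. Hence
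\[
v'\Bigl(\sum a_\gamma t^\gamma\Bigr)\colonequals\min_\gamma\,\{v(a_\gamma)+\gamma\}
\]
is defined. It is a valuation, as one sees by considering in each factor of a product the least exponent at which the minimum is attained. The $k'$-linear extension of $D_i$ acts on coefficients. So \eqref{eq:first} holds for $v'$ on $K\otimes_kk'$, and then on its fraction field $K'$, by the quotient rule. The first case applies to the extension $K'$ of $k'$, and restriction to $K$ finishes the proof.
\end{proof}

The reason for introducing $\tau$ is that, near a given valuation, it can be bounded by looking only at the subfield $k(g)$. The argument is a form of Newton's method; compare \cite{Elkik}.

\begin{lemma}
\label{lem:persist}
If $\tau(v,g)<\delta$, then $v$ has a neighborhood $U$ in $\Val K$ such that for $w\in U$
\[
\tau(w|_{k(g)},g)\le\delta\quad\text{implies}\quad\tau(w,g)\le3\delta\,.
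\]
\end{lemma}

\begin{proof}
Write $K=k(g)[z]$ with $z\ne0$. Let $P=\sum_i p_iZ^i$ be the minimal polynomial of $z$, and set $u\colonequals P'(z)$, which is nonzero. Choose a real number $C$ greater than $|v(z)|$, $|v(u)|$, and $|v(p_iz^i)|$ for each $p_i\ne0$. Choose an integer $N$ with $N\delta\ge6C$. Let $U$ consist of the valuations $w$ that satisfy the same bounds by $C$, and for which
\[
w(T_\alpha z)\ge w(z)-\delta|\alpha|\quad\text{and}\quad w(T_\alpha u)\ge w(u)-\delta|\alpha|\qquad\text{for }0<|\alpha|<N.
\]
These finitely many inequalities are strict at $v$, so $U$ is a neighborhood of $v$.

Fix $w\in U$ with $\tau(w|_{k(g)},g)\le\delta$. Let $z_N$ be the part of $Tz$ of degree less than $N$, and define $Q_j\in K[[s]]$ by
\[
\sum_i T(p_i)(z_N+Y)^i=\sum_jQ_jY^j\,.
\]
Since $w_\delta(Tp_i)=w(p_i)$ and $w_\delta(z_N)=w(z)$, one has
\[
w_{2\delta}(Q_j)\ge w_\delta(Q_j)\ge-(j+1)C\qquad\text{for all }j\ge0.
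\]
Modulo $(s)^N$ there are congruences $Q_0\equiv0$ and $Q_1\equiv Tu$. On $(s)^N$ one has $w_{2\delta}\ge w_\delta+6C$. Therefore $w_{2\delta}(Q_0)\ge5C$, and the part of $Q_1$ of degree at least $N$ has $w_{2\delta}\ge4C>w(u)$. Given the definition of $U$, it follows that $Q_1=u(1+G)$ with $G\in(s)$ and $w_{2\delta}(G)\ge0$. Hence $w_{2\delta}(Q_1^{-1})\ge-C$.

The series $y\colonequals Tz-z_N$ has no constant term and satisfies
\[
y=-Q_1^{-1}\Bigl(Q_0+\sum_{j\ge2}Q_jy^j\Bigr)\,.
\]
The terms of degree $m$ on the right involve only the terms of $y$ of degree less than $m$. For $j\ge2$ one has $-C-(j+1)C+4jC\ge4C$, so induction on $m$ yields $w_{2\delta}(y)\ge4C$.

In particular $w_{2\delta}(Tz)>-\infty$, and so $w_{2\delta}(Tf)>-\infty$ for each $f$ in $K=k(g)[z]$. By \ref{ss:taylor}, for $f\ne0$ one then has
\[
w_{3\delta}(Tf)+w_{3\delta}(T(f^{-1}))=0\,.
\]
The constant terms show that the two summands are at most $w(f)$ and $-w(f)$, respectively. Thus $w_{3\delta}(Tf)=w(f)$.
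\end{proof}

Next we adapt the coordinates to the valuation, without increasing $\sigma$.

\begin{lemma}
\label{lem:adapt}
Let $v\in\Val K$ and set $r\colonequals r(v)$. Given coordinates $g$, there are coordinates $h$ such that $\sigma(v,h)\le\sigma(v,g)$ and $v$ is monomial in $h_1,\dots,h_r$.
\end{lemma}

\begin{proof}
Suppose $v$ is monomial in $g_1,\dots,g_{i-1}$ for some $1\le i\le r$. It suffices to modify $g_i$ so that $v$ becomes monomial in $g_1,\dots,g_i$ and $\sigma$ does not increase.

Set $L\colonequals k(g_1,\dots,g_{i-1})$. Let $H$ consist of those $f\in K^\times$ for which there exist $m\ge1$ and $b\in L^\times$ such that $f^m/b$ has value zero and its residue is algebraic over the residue field of $L$. Then $H$ is a subgroup and $K^\times/H$ is torsion-free. Moreover $H\ne K^\times$, since $r(v|_L)=i-1<r$.

If $f\notin H$, then $v(\sum b_jf^j)=\min_j v(b_jf^j)$ for all $b_j\in L$. Indeed, when no positive multiple of $v(f)$ is in $v(L^\times)$, the nonzero terms have distinct values. Otherwise take the least $m\ge1$ with $v(f^m)=v(b)$ for some $b\in L^\times$. A cancellation among the terms of least value would make the residue of $f^m/b$ algebraic over the residue field of $L$.

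Pick $a\in K^\times\setminus H$. The element $g_ia^m$ lies in $H$ for at most one integer $m$. Replacing $g_i$ by $g_ia^m$ multiplies $\dlog g$ by $1+me$, where $e\colonequals D_ia/a$. So if $v(1+me)\le0$, the new tuple is again a system of coordinates and $\sigma$ has not increased. This inequality holds for infinitely many $m\ge1$: if it fails for $m$, then $1+2me=2(1+me)-1$ has value zero, so it holds for $2m$. Any such $m$ with $g_ia^m\notin H$ will do.
\end{proof}

The last ingredient lifts a perturbation of a valuation through a finite extension.

\begin{lemma}
\label{lem:lift}
Let $v\in\Val K$, let $\Gamma\subseteq\bbR$ be the $\bbQ$-span of $v(K^\times)$, and let $g$ be coordinates. For each finite set $F\subseteq K^\times$ there are finite sets $F_0\subseteq k(g)^\times$ and $\Sigma\subseteq\Gamma$ with the following property.

If a $\bbQ$-linear map $\lambda\colon\Gamma\to\bbR$ preserves signs on $\Sigma$, and $w_0\in\Val k(g)$ agrees with $\lambda v$ on $F_0$, then $w_0$ has an extension $w\in\Val K$ that agrees with $\lambda v$ on $F$.
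\end{lemma}

\begin{proof}
Write $F=\{f_1,\dots,f_m\}$ and $e\colonequals[K:k(g)]$. For $1\le j\le em$ set
\[
h_j\colonequals f_1\,f_2^{\,j}\,f_3^{\,j^2}\cdots f_m^{\,j^{m-1}},
\]
and let $\sum_ic_{ij}Z^i$ be the minimal polynomial of $h_j$ over $k(g)$. Take for $F_0$ the set of nonzero $c_{ij}$, and for $\Sigma$ the set of differences between the numbers $v(c_{ij}h_j^i)$ with $c_{ij}\ne0$.

Let $\lambda$ and $w_0$ be as in the statement, and extend $w_0$ to a valuation $\overline w$ on an algebraic closure of $k(g)$. For each $j$, the minimum over $i$ of $v(c_{ij})+i\,v(h_j)$ is attained at least twice. By the choice of $\Sigma$, the same is true of $w_0(c_{ij})+i\,\lambda v(h_j)$. The Newton polygon then gives a root of $\sum_ic_{ij}Z^i$ with value $\lambda v(h_j)$. In other words, there is a $k(g)$-embedding $\iota_j$ of $K$ in the algebraic closure such that $\overline w(\iota_jh_j)=\lambda v(h_j)$.

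There are $e$ embeddings, so one of them, say $\iota$, equals $\iota_j$ for at least $m$ indices $j$. Set $w\colonequals\overline w\circ\iota$. For these indices
\[
\sum_{i=1}^mj^{\,i-1}\bigl(w(f_i)-\lambda v(f_i)\bigr)=0\,.
\]
As Vandermonde determinants are nonzero, $w(f_i)=\lambda v(f_i)$ for each $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We begin with a reduction that serves for both parts. Choose $\delta>0$, and shrink $\eps$, so that
\[
A(v,\omega)+\eps+3n\delta<c\,.
\]
Set $r\colonequals r(v)$. By \eqref{eq:slack} and Lemma~\ref{lem:adapt}, there are coordinates $g$ such that $\sigma(v,g)<\delta/2$ and $v$ is monomial in $g_1,\dots,g_r$. Lemma~\ref{lem:compare} gives $\tau(v,g)<\delta$; let $U$ be the neighborhood from Lemma~\ref{lem:persist}. Enlarging $F$ and shrinking $\eps$ again, we may assume that $F$ contains $\omega/\dlog g$, and that $U$ contains each valuation that differs from $v$ by less than $\eps$ on $F$. Let $\Gamma$, $F_0$ and $\Sigma$ be as in Lemma~\ref{lem:lift}.

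Suppose we have a $\bbQ$-linear map $\lambda\colon\Gamma\to\bbR$ and a valuation $w_0\in\Val k(g)$ such that
\begin{enumerate}[\quad\rm(a)]
\item
$\lambda$ preserves signs on $\Sigma\cup v(F)$, and moves each element of $v(F)$ by less than $\eps$;
\item
$w_0=\lambda v$ on $F_0$;
\item
$\tau(w_0,g)\le\delta$.
\end{enumerate}
Then Lemma~\ref{lem:lift} gives an extension $w$ of $w_0$ with $w=\lambda v$ on $F$. It lies in $U$, so $\tau(w,g)\le3\delta$, and hence $\sigma(w,g)\le3n\delta$ by Lemma~\ref{lem:compare}. Now \eqref{eq:slack} yields
\[
A(w,\omega)\le v\Bigl(\frac{\omega}{\dlog g}\Bigr)+\eps+3n\delta\le A(v,\omega)+\eps+3n\delta<c\,.
\]

(1) By descending induction on $r$, it suffices to find, when $r<n$, a valuation $w$ with $w=v$ on $F$, with $A(w,\omega)<c$, and with $r(w)=r+1$. We take for $\lambda$ the inclusion, and construct $w_0$ satisfying (b) and (c) with $r(w_0)=r+1$.

Set $L\colonequals k(g_1,\dots,g_{n-1})$ and $t\colonequals g_n$. The field $L$ contains $g_1,\dots,g_r$, so $r(v|_L)=r$. Extend $v$ from $L(t)$ to $\overline L(t)$. Let $R\subseteq\overline L$ consist of $0$ and the zeros and poles of the elements of $F_0$, viewed as rational functions of $t$. Choose $a\in R$ for which $\mu\colonequals v(t-a)$ is largest. Define $w_0$ on $\overline L(t)$ by
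\[
w_0\Bigl(\sum_jb_j(t-a)^j\Bigr)\colonequals\min_j\,\{v(b_j)+j\mu\}\qquad\text{for }b_j\in\overline L\,.
\]
This is the point of the Berkovich line~\cite{Berkovich} given by a closed disc that contains $v$. It is a Gauss extension of $v|_{\overline L}$, so its restriction to $k(g)=L(t)$ has $r(w_0)=r+1$.

For each $b\in\overline L$ one has
\[
w_0(t-b)=\min\{\mu,v(a-b)\}=\min\{\mu,v(t-b)\}\,.
\]
When $b$ is in $R$ this equals $v(t-b)$. Therefore (b) holds, and $w_0(g_i)=v(g_i)$ for all $i$. The same formula shows that
\[
w_0(f)=\min_j\,\{v(\partial_t^{[j]}f)+j\mu\}\qquad\text{for }f\in\overline L[t]\,.
\]
Indeed, the right hand side is the value of $f(t+Y)$ under a Gauss valuation on $\overline L(t)[Y]$. So both sides take products to sums, and they agree on constants and on linear factors.

The Hasse derivatives commute with each other and preserve $L[t]$. Since $\tau(v,g)<\delta$, for $f\in L[t]$ one obtains
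\begin{align*}
w_0(T_\alpha f)&=v(g^\alpha)+\min_j\,\{v(\partial_t^{[j]}\partial^{[\alpha]}f)+j\mu\}\\
&=\min_j\,\{v(T_\alpha(\partial_t^{[j]}f))+j\mu\}\\
&\ge w_0(f)-\delta|\alpha|\,.
\end{align*}
By \ref{ss:taylor} the inequality passes to quotients of polynomials. This proves (c), and with it (1).

(2) In view of (1) we may assume, before making the reduction above, that $v$ is Abhyankar. Then $v$ is monomial in $g_1,\dots,g_n$.

Let $\Delta$ be $v(k^\times)$ when this group is nonzero, and $\bbQ$ otherwise; it is a dense $\bbQ$-subspace of $\bbR$. The $\bbQ$-vector space $\Gamma/v(k^\times)$ has finite dimension. Hence, given a finite subset of $\Gamma$, there is a $\bbQ$-linear map $\lambda\colon\Gamma\to\Delta$ that fixes $v(k^\times)$ and is arbitrarily close to the inclusion on that subset. When it is close enough, it preserves signs there.

Write each element of $F_0$ as a quotient of polynomials in $g$. Choose $\lambda$ as above so that (a) holds, and so that $\lambda$ preserves the order among the values of the terms of these polynomials. Let $w_0$ be the valuation on $k(g)$ that is monomial in $g$ and has $w_0(g_i)=\lambda v(g_i)$. It satisfies (b). Since $T_\alpha(g^\beta)=\binom{\beta}{\alpha}g^\beta$, one has $\tau(w_0,g)=0$, so (c) holds as well. The resulting valuation $w$ is Abhyankar and takes values in $\Delta$. When $k$ is trivially valued its value group is finitely generated, and hence cyclic. In either case $w$ is divisorial.

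Finally, let $\phi$ be a lower semicontinuous function that agrees with $A(-,\omega)$ on divisorial valuations. By (2), for $c>A(v,\omega)$ each neighborhood of $v$ meets the closed set where $\phi\le c$. Thus $\phi(v)\le A(v,\omega)$.
\end{proof}

It follows that log canonicity, which is defined by divisors, gives an inequality for every valuation. Suppose $k$ is trivially valued. Let $X$ be a normal variety with function field $K$, and $B$ a $\bbQ$-divisor such that $m(K_X+B)$ is Cartier. For $v$ with a center on $X$ set
\[
A_{X,B}(v)\colonequals A(v,\omega)+v(h)/m\,,
\]
where $h\omega^{\otimes m}$ generates $\mathcal O_X(m(K_X+B))$ at the center of $v$. By Remark~\ref{rem:divisor} this extends the usual log discrepancy of the pair.

\begin{corollary}
\label{cor:pairs}
Let $\fa$ be a nonzero ideal on $X$ and $c$ a real number. If the inequality $A_{X,B}(v)\ge c\,v(\fa)$ holds for $v=\ord_E$, for each prime divisor $E$ over $X$, then it holds for each $v\in\Val K$ with a center on $X$.
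\end{corollary}

\begin{proof}
Suppose it fails for $v$. Choose an affine open set that contains the center of $v$ and on which $h\omega^{\otimes m}$ is a generator. Let $F$ consist of $h$, nonzero generators of the coordinate ring, and nonzero generators of $\fa$. Theorem~\ref{thm:approx} gives a divisorial valuation $w$ that violates the inequality and has a center on this open set, since signs are preserved on $F$. The trivial valuation satisfies the inequality, so $w$ is a positive multiple of some $\ord_E$, contrary to the hypothesis.
\end{proof}

\section{Jet schemes and thresholds in families}
\label{sec:families}
From now on ground fields are trivially valued. We fix variables $x=(x_1,\dots,x_n)$, with $n\ge1$, and write $\fm$ for the ideal they generate.

\subsection{Jet schemes}
\label{ss:jets}
Let $\kappa$ be a field and $\fa\subseteq\fm$ an ideal of $\kappa[[x]]$. For $N\ge1$ let $J_N(\fa)$ be the closed subscheme of $\bbA^{n(N-1)}_\kappa$ that parametrizes the tuples
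\[
\gamma_i=\sum_{j=1}^{N-1}\gamma_{ij}t^j\qquad(1\le i\le n)
\]
with $f(\gamma)\equiv0$ modulo $t^N$ for each $f\in\fa$. Set
\[
\ell_N(\fa)\colonequals n-\frac{\dim J_N(\fa)}{N}\qquad\text{and}\qquad\lct(\fa)\colonequals\inf_{N\ge1}\ell_N(\fa)\,.
\]
These numbers do not change under extensions of $\kappa$. Lemma~\ref{lem:formula} justifies the notation. When $\fa\subseteq\fm$ is an ideal of $\Lambda[[x]]$, for a Noetherian ring $\Lambda$, and $\fp$ is in $\Spec\Lambda$, we write $\fa(\fp)$ for the ideal it generates in $\overline{\kappa(\fp)}[[x]]$.

The next two lemmas are essentially contained in \cite{Mustata,Zhu}; we include the arguments.

\begin{lemma}
\label{lem:jets}
With notation as in \ref{ss:jets}, the following statements hold.
\begin{enumerate}[\quad\rm(1)]
\item
For $D\ge1$ one has $\ell_N(\fa)\le\ell_N(\fa+\fm^D)\le\ell_N(\fa)+n/D$, and likewise for $\lct$.
\item
The function $\fp\mapsto\ell_N(\fa(\fp))$ on $\Spec\Lambda$ is lower semicontinuous and takes finitely many values. In particular, $\lct(\fa(\fq))\le\lct(\fa(\fp))$ whenever $\fp\subseteq\fq$.
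\end{enumerate}
\end{lemma}

\begin{proof}
The equations of $J_N(\fa)$ are homogeneous of positive degree when $\gamma_{ij}$ has degree $j$. Hence each irreducible component contains the origin. As a set, $J_N(\fa+\fm^D)$ is cut out in $J_N(\fa)$ by the equations $\gamma_{ij}=0$ with $j<N/D$. There are at most $nN/D$ of these, so (1) follows from Krull's height theorem.

The schemes $J_N(\fa(\fp))$ are the geometric fibers of a scheme of finite type over $\Lambda$, and their dimensions can be computed along the zero section. So (2) follows from Chevalley's theorem on the dimension of fibers.
\end{proof}

\begin{lemma}
\label{lem:formula}
Let $X$ be a smooth variety of dimension $n$ over an algebraically closed field $\kappa$, let $\fa$ be an ideal on $X$, and let $\xi\in V(\fa)$ be a closed point. If $\widehat\fa$ is the ideal generated by $\fa$ in $\widehat{\mathcal O}_{X,\xi}\cong\kappa[[x]]$, then $\lct_\xi(\fa)=\lct(\widehat\fa)$.
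\end{lemma}

\begin{proof}
Both sides vanish when $\fa=0$, so assume $\fa\ne0$. Set $Y\colonequals V(\fa)$ and write $Y_{N-1}\subseteq X_{N-1}$ for the schemes of jets of order $N-1$. The dimension of $X_{N-1}$ is $nN$, and the fiber of $Y_{N-1}$ over $\xi$ is $J_N(\widehat\fa)$. We use two results of Zhu, stated in the introduction of \cite{Zhu} and valid over any perfect field.
\begin{enumerate}[\quad\rm(a)]
\item
The infimum of $A_X(E)/\ord_E(\fa)$ over all prime divisors $E$ over $X$ equals the infimum over $N$ of $\operatorname{codim}(Y_{N-1},X_{N-1})/N$.
\item
For each such $E$ and each $q\ge1$, there is an irreducible closed cylinder of codimension $qA_X(E)$ in the arc space of $X$ whose generic arc defines the valuation $q\ord_E$.
\end{enumerate}
When $Y$ is supported at $\xi$, the lemma is (a). In general, this case and Lemma~\ref{lem:jets} give
\[
\lct_\xi(\fa)\le\lct_\xi(\fa+\fm_\xi^D)=\lct(\widehat\fa+\fm^D)\le\lct(\widehat\fa)+n/D
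\]
for all $D$. Hence $\lct_\xi(\fa)\le\lct(\widehat\fa)$.

Conversely, suppose the center of $E$ contains $\xi$ and $\ord_E(\fa)>0$. Set $N\colonequals q\ord_E(\fa)$. The image in $X_{N-1}$ of the cylinder in (b) lies in an irreducible component $W$ of $Y_{N-1}$, and $\dim W\ge nN-qA_X(E)$. This component is stable under the substitutions $t\mapsto at$, including $a=0$, so its image in $X$ is closed. The image contains the generic point of the center of $E$, and hence it contains $\xi$. The fiber of $W$ over $\xi$ has dimension at least $\dim W-n$, so
\[
\ell_N(\widehat\fa)\le\frac{qA_X(E)+n}{q\ord_E(\fa)}\,.
\]
Letting $q$ tend to infinity gives the reverse inequality.
\end{proof}

Theorem~\ref{thm:approx} enters in the next proof. Ultraproducts were used to study limits of thresholds by de Fernex and Musta\c{t}\u{a}~\cite{dFM}, and limits of valuations with bounded log discrepancy appear in \cite{JM,Canton}.

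\begin{proposition}
\label{prp:formal}
For any Noetherian ring $\Lambda$ and any ideal $\fa\subseteq\fm$ of $\Lambda[[x]]$, the function $\fp\mapsto\lct(\fa(\fp))$ is lower semicontinuous on $\Spec\Lambda$.
\end{proposition}

\begin{proof}
A uniform limit of lower semicontinuous functions is lower semicontinuous. By Lemma~\ref{lem:jets}(1) we may thus assume that $\fa$ contains $\fm^D$ for some $D\ge1$. Then $\fa$ is generated by polynomials $f_1,\dots,f_m\in\Lambda[x]$, among which we include $x_1^D,\dots,x_n^D$.

Fix $c\ge0$ and set $Z\colonequals\{\fp\mid\lct(\fa(\fp))\le c\}$. This set is stable under specialization, by Lemma~\ref{lem:jets}(2). To prove that it is closed, it suffices to verify that it contains the generic points of its closure. Passing to a quotient of $\Lambda$, we may assume that $\Lambda$ is a domain and $Z$ is dense. We have to prove that the zero ideal is in $Z$.

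Choose an ultrafilter $\mathcal U$ on $Z$ that contains the intersection of $Z$ with each nonempty open subset of $\Spec\Lambda$. The ultraproduct $k$ of the fields $\overline{\kappa(\fp)}$ is algebraically closed, and the natural map $\Lambda\to k$ is injective. It therefore suffices to prove that $\lct(\fa\,k[[x]])\le c$.

Fix $0<\eps<1$ and set $\omega\colonequals dx_1\wedge\dots\wedge dx_n$. By Lemma~\ref{lem:formula} and Remark~\ref{rem:divisor}, for each $\fp\in Z$ there is a divisorial valuation $v_\fp$ on $\overline{\kappa(\fp)}(x)$, nonnegative on polynomials, such that
\[
v_\fp(f_j)\ge1\quad\text{for all $j$}\qquad\text{and}\qquad A(v_\fp,\omega)\le c+\eps\,.
\]
Each $h\in k[x]$ is represented by a family of polynomials $h_\fp\in\overline{\kappa(\fp)}[x]$ of bounded degree. Set
\[
v(h)\colonequals\lim_{\mathcal U}v_\fp(h_\fp)\in[0,\infty]\,.
\]
The function $v$ vanishes on $k^\times$ and satisfies the axioms of a valuation, except that it might be infinite on a nonzero polynomial. Moreover $v(f_j)\ge1$ for each $j$.

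Let $g_1,\dots,g_n\in k[x]$ have nonzero Jacobian determinant $J(g)$. For $\mathcal U$-almost all $\fp$ their representatives are coordinates on $\overline{\kappa(\fp)}(x)$. Since $\omega/\dlog g=g_1\cdots g_n/J(g)$, the bound on $A(v_\fp,\omega)$ gives, in the limit,
\begin{equation}
\label{eq:jacobian}
v(g_1)+\dots+v(g_n)\le c+\eps+v(J(g))\,.
\end{equation}

We claim that the prime ideal $P\colonequals\{h\in k[x]\mid v(h)=\infty\}$ is zero. If not, take a nonzero $h\in P$ of least degree. It is irreducible and $k$ is perfect, so $\partial h/\partial x_i\ne0$ for some $i$. This derivative has smaller degree, so it is not in $P$. Now apply \eqref{eq:jacobian} to $h$ and the variables other than $x_i$. The left hand side is infinite and the right hand side is finite, which is absurd.

Thus $v$ extends to a valuation on $k(x)$. For arbitrary coordinates $g$ on $k(x)$, write each $g_i$ as a quotient of polynomials. Then $\dlog g$ becomes a sum of forms $\pm\dlog h$, with $h$ a tuple of polynomials. By \eqref{eq:jacobian} each of these satisfies $v(\dlog h/\omega)\ge-c-\eps$, and hence so does $\dlog g$. This says that $A(v,\omega)\le c+\eps$.

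Theorem~\ref{thm:approx} now gives a divisorial valuation $w$ on $k(x)$ with
\[
w(f_j)>1-\eps\quad\text{for all $j$}\qquad\text{and}\qquad A(w,\omega)<c+2\eps\,.
\]
In particular $w(x_i)>0$ for each $i$. So $w$ is a positive multiple of $\ord_E$, for a prime divisor $E$ over $\bbA^n_k$ centered at the origin. Remark~\ref{rem:divisor} and Lemma~\ref{lem:formula} yield
\[
\lct(\fa\,k[[x]])\le\frac{c+2\eps}{1-\eps}\,.
\]
Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsc}]
The threshold is infinite outside $V(\fa)$, so it suffices to prove that it is lower semicontinuous on $V(\fa)$. This is a local question. We may thus assume that $S=\Spec R$ and $X=\Spec B$, with $B$ \'etale over a polynomial ring in $n$ variables over $R$. When $n=0$ the threshold vanishes on $V(\fa)$, so assume $n\ge1$.

Set $\Lambda\colonequals B/\fa$. The completion of $\Lambda\otimes_RB$ along the kernel of the multiplication map to $\Lambda$ is isomorphic to $\Lambda[[x]]$, and $1\otimes\fa$ generates an ideal $\fb\subseteq\fm$ in it. For $\xi\in\Spec\Lambda$, the ideal $\fb(\xi)$ is the one generated by $\fa$ in the completed local ring of $X\times_S\Spec\overline{\kappa(\xi)}$ at the point defined by $\xi$. Hence $\lct_\xi(X/S,\fa)=\lct(\fb(\xi))$, by Lemma~\ref{lem:formula}, and Proposition~\ref{prp:formal} applies.

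The threshold on the geometric fiber over $s$ is the infimum of $\lct_\xi(X/S,\fa)$ over the closed points $\xi$ of $X_s$. A lower semicontinuous function on a nonempty Noetherian scheme attains its minimum, and does so at a closed point. Therefore the set of $s$ where the threshold is at most $c$ is the image of the closed set $\{\xi\mid\lct_\xi(X/S,\fa)\le c\}$. When $X\to S$ is proper this image is closed.
\end{proof}

Applied to a universal family over $\bbZ$, semicontinuity shows that jets of bounded order compute all thresholds to a prescribed accuracy.

\begin{corollary}
\label{cor:uniform}
For each $n\ge1$ and $\eps>0$ there is an integer $M$ such that
\[
\min_{N\le M}\ell_N(\fa)\le\lct(\fa)+\eps
\]
for every field $\kappa$ and every ideal $\fa\subseteq\fm$ of $\kappa[[x_1,\dots,x_n]]$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:jets}(1), it suffices to prove this, for every $\eps$, for the ideals that contain a fixed power $\fm^D$. These ideals are generated by $\fm^D$ and a bounded number of polynomials of degree less than $D$. So they are all specializations of one ideal $\fb\subseteq\fm$ of $\Lambda[[x]]$, where $\Lambda$ is a polynomial ring over $\bbZ$.

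Given $\fp\in\Spec\Lambda$, choose $N$ with $\ell_N(\fb(\fp))<\lct(\fb(\fp))+\eps/2$. Consider the set of primes $\fq$ with
\[
\ell_N(\fb(\fq))=\ell_N(\fb(\fp))\qquad\text{and}\qquad\lct(\fb(\fq))>\lct(\fb(\fp))-\eps/2\,.
\]
It contains $\fp$, and it is constructible by Lemma~\ref{lem:jets}(2) and Proposition~\ref{prp:formal}. On it one has $\ell_N<\lct+\eps$. Since $\Spec\Lambda$ is compact in the constructible topology, finitely many of these sets cover it.
\end{proof}

In characteristic zero the next statement is due to de Fernex and Musta\c{t}\u{a}~\cite{dFM}.

\begin{corollary}
\label{cor:limits}
Fix $n\ge1$ and a prime number $p$. The numbers $\lct(f)$, where $f$ is a nonunit power series in $n$ variables over a field of characteristic $p$, form a closed subset of $\bbR$.
\end{corollary}

\begin{proof}
Suppose $f_i\in\kappa_i[[x]]$ and $\lct(f_i)$ converges to $c$. Let $\kappa$ be a nonprincipal ultraproduct of the $\kappa_i$, and let $f\in\kappa[[x]]$ be the series whose coefficients are the classes of the coefficients of the $f_i$. By Lemma~\ref{lem:jets}(2), each $\ell_N$ is a constructible function, over $\bbZ$, of the coefficients of degree less than $N$. Hence $\ell_N(f)=\ell_N(f_i)$ for almost all $i$. Corollary~\ref{cor:uniform} then gives, for each $\eps>0$, that $|\lct(f)-\lct(f_i)|\le\eps$ for almost all $i$. Thus $\lct(f)=c$.
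\end{proof}

\begin{remark}
\label{rem:further}
The divisorial valuation in Theorem~\ref{thm:approx} may have a larger log discrepancy than $v$, although by an arbitrarily small amount. For this reason our arguments do not show that the locus where the threshold is at least $c$ is open, or that a family has only finitely many thresholds. Both statements would follow from Theorem~\ref{thm:lsc} and the ascending chain condition for thresholds on smooth varieties of a given dimension, over all fields. Indeed, the values of a lower semicontinuous function on a Noetherian space satisfy the descending chain condition. We have not been able to prove the ascending chain condition in positive characteristic.
\end{remark}

\end{document}
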